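\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\D{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}
\def\wt{\widetilde}
\def\del{\partial}
\def\Re{\operatorname{Re}}

\title{Analytic conjugacy of algebraic billiard maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We answer Guillemin's conjugacy question affirmatively for analytic conjugacies
between generic algebraic billiard tables of degree at least four.
It suffices that the conjugacy be defined near one point of the boundary of the
phase cylinder: it is then a similarity composed with an iterate of the billiard map.
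\end{abstract}
\maketitle

\section{Introduction}
\subsection{Billiard maps and their conjugacies}
Let $\gamma$ be an analytic arc of non-vanishing curvature in the Euclidean plane.
Its \textit{billiard map} $T$ sends a chord $(P_0,P_1)\in\gamma\times\gamma$ to the
reflected chord $(P_1,P_2)$. It is analytic near the diagonal, which it fixes pointwise.
If $\gamma$ bounds a convex table, the diagonal corresponds to the boundary of the phase
cylinder, and the usual coordinates (arc length, angle) are analytic coordinates there.

Let $\wt\gamma$ be a second arc, with billiard map $\wt T$.
A \textit{local analytic conjugacy} is a germ of an analytic diffeomorphism $\Phi$,
from a diagonal point of $\gamma\times\gamma$ to one of $\wt\gamma\times\wt\gamma$,
such that $\Phi\circ T=\wt T\circ\Phi$.

A question attributed to Guillemin asks whether two convex tables with conjugate
billiard maps are similar \cite{KK,Gl1,CDGP}; the version for conjugacies near the
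boundary is \cite[Question 2]{KS}. We study it for local analytic conjugacies between
algebraic tables.

\subsection{Ordinary curves}
Our genericity assumption concerns the complex projective curve containing $\gamma$.
Recall that a line is \textit{isotropic} if it passes through one of the two circular
points at infinity.

\begin{definition}\label{Ord}
An irreducible complex plane curve is \textit{ordinary} if
\begin{enumerate}
\item all its branches are smooth, and its geometric genus is at least two;
\item its branches meet the line at infinity transversally and away from the circular points;
\item every flex is simple, lies in the affine plane, and has a non-isotropic tangent.
\end{enumerate}
\end{definition}

For each $d\geq4$, all curves in a non-empty Zariski open set of curves of degree $d$
are ordinary. In particular, almost every real curve of degree $d$ is ordinary.

The flexes play the main role, although none of them lies on $\gamma$.
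At a flex, the billiard map rescales to a parabolic germ in one variable with a
non-trivial Stokes phenomenon. At every other point it rescales to a M\"obius map.
We continue a conjugacy along the complex curve and show that it must send flexes to
flexes. A linear difference equation over the parabolic germ, which has no convergent
solution, then forces a certain meromorphic one-form to have too many zeros.

\subsection{Main result}
We prove the following two theorems.

\begin{theorem}[Theorem \ref{Main}]\label{IA}
Suppose that $\gamma$ and $\wt\gamma$ lie on ordinary curves, of arbitrary degrees.
Then every local analytic conjugacy has the form $(G\times G)\circ T^n$,
where $G$ is a similarity of the plane and $n\in\Z$.
In particular, two such ovals whose billiard maps are analytically conjugate near one
boundary point are similar.
\end{theorem}

\begin{theorem}[Theorem \ref{Deg}]\label{IB}
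For each $d\geq4$ there is a non-empty Zariski open set $\mathcal U_d$ of curves of
degree $d$ such that the same conclusion holds whenever $\gamma$ lies on a curve in
$\mathcal U_d$ and $\wt\gamma$ lies on any algebraic curve of degree at most $d$.
\end{theorem}

Analyticity cannot be dropped from these local statements, since any two germs are
smoothly conjugate by Melrose's theorem \cite{Me}; see also \cite{Gl1}.
Oshima \cite{Os} showed that Melrose's theorem on glancing hypersurfaces fails in the
analytic category, and Voronin \cite{Vo} found functional moduli for pairs of
involutions. Some assumption on the curves is also needed, since action-angle
coordinates conjugate the germs for any two ellipses.

Guillemin's question has an affirmative answer when one table is a disc, by Bialy's
theorem \cite{Bi}, and when both are ellipses, by Kaloshin and Koudjinan \cite{KK}.
The recently announced proof of the near-boundary Birkhoff conjecture \cite{OA} extends
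the latter result to the case where only one table is assumed to be an ellipse.
For non-integrable tables, \cite{KK} gives a sequence of invariants of smooth conjugacy,
and Colin de Verdi\`ere \cite{CdV} recovers analytic tables with two axes of symmetry
from data at a non-resonant orbit of period two.
A general statement was proposed in the preprint \cite{KS}, but the later papers
\cite{KK,Gl1,CDGP} treat the question as open.
Our theorems need neither integrability nor symmetry.
They do not settle the question for merely continuous or smooth conjugacies, or for
arbitrary pairs of tables.

Several ideas in the proof have precedents. Complex flexes obstruct polynomial
integrability in \cite{Ta,BM,Gl2}. Rescaling at a complex singularity goes back to
Lazutkin \cite{La2}, and its relevance near the boundary of a billiard is suggested by
the experiments in \cite{MRT}. The continuation arguments in \S\ref{SModel} are in the
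tradition of Baker's work on fractional iterates \cite{Ba}.

\subsection{Outline of the paper}
In \S\ref{SPrel}, we set up complex billiard maps and continue conjugacies along the curve.
In \S\ref{SFlex}, we analyze a conjugacy near a flex, and in \S\ref{SRig}, we deduce the
main theorems. Both sections rely on Theorem \ref{Model}, whose proof occupies
\S\ref{SModel}.

\section{Preliminaries}\label{SPrel}
From now on all objects are complex. Those attached to the second curve carry a tilde.

\subsection{Complex billiard maps}
\subsubsection{The reflection law}
We use coordinates $(z,w)$ on $\C^2$ in which the real plane is $w=\bar z$.
A \textit{similarity} is an affine map preserving $dz\,dw$ up to a factor, or equivalently
a projective map preserving the pair of circular points.
Let $C$ be an irreducible plane curve other than a line, identified with its normalization.
A point of $C$ is \textit{regular} if it lies in $\C^2$ and $z'w'(z'w''-w'z'')\neq0$ there,
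for a local coordinate $t$. The finitely many other points are \textit{special}.

Put $m(t_0,t_1)=(w(t_1)-w(t_0))/(z(t_1)-z(t_0))$. The reflection law is
\begin{equation}\label{Law}
m(t_0,t_1)\,m(t_1,t_2)=m(t_1,t_1)^2 .
\end{equation}
Near a regular point it has a unique holomorphic solution
$t_2=2t_1-t_0+O((t_1-t_0)^2)$, and we set $T(t_0,t_1)=(t_1,t_2)$.

\subsubsection{Lazutkin coordinates}
Let $\psi=\frac1{2i}\log(dw/dz)$ be the tangent angle, and consider the meromorphic
sextic differential
\[
q=(d\psi)^4\,dz\,dw
\]
on $C$. A \textit{Lazutkin coordinate} \cite{La1} is a local function $x$ with $(dx)^6=q$.
It is unique up to a sixth root of unity and an additive constant. Given $x$, put
\[
g=\frac{d\psi}{dx},\qquad ds=\frac{dx}{g^{2}},\qquad J=\frac{g''}{g}+\frac{g^2}{8},
\]
where primes now denote $d/dx$. Then $ds^2=dz\,dw$, and the curvature is
$\kappa=d\psi/ds=g^3$. The quadratic differential $J\,dx^2$ does not depend on $x$.
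The function $J$ also appears in \cite[(3.1)]{CDGP}.

\subsubsection{The generating function}
On chords we use the coordinates $x=x_0$ and $y=x_1-x_0$.
Let $\sigma=s_1-s_0$, let $L\sim\sigma$ be the length of the chord, and put $S=24(\sigma-L)$.
Let $\del_0,\del_1$ be the derivatives in the two endpoints. By \eqref{Law},
\begin{equation}\label{EL}
\del_1S(x_0,x_1)+\del_0S(x_1,x_2)=0 .
\end{equation}
Hence $\alpha=-\del_0S\,dx_0$ satisfies $T^*\alpha-\alpha=dS$, and $T$ preserves
$\Omega=d\alpha$.

\begin{lemma}\label{Exp}
We have $S=y^3-\frac1{10}J(x+\frac y2)\,y^5+O(y^7)$, and
\[
T(x,y)=(x+y,\ y+N(x,y)),\qquad N=\tfrac1{15}J'(x)\,y^4+O(y^5).
\]
In particular, $\Omega=6y(1+O(y))\,dy\wedge dx$.
\end{lemma}
\begin{proof}
Expand $L^2=\int e^{i\psi}ds\int e^{-i\psi}ds$ and $y=\int\kappa^{2/3}ds$ about the
midpoint of the arc. With dots denoting $d/ds$, this gives
\begin{align*}
S&=\kappa^2\sigma^3\Big[1+\sigma^2\Big(\frac{\ddot\kappa}{20\kappa}
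 +\frac{\dot\kappa^2}{60\kappa^2}-\frac{\kappa^2}{80}\Big)+O(\sigma^4)\Big],\\
y^3&=\kappa^2\sigma^3\Big[1+\sigma^2\Big(\frac{\ddot\kappa}{12\kappa}
 -\frac{\dot\kappa^2}{36\kappa^2}\Big)+O(\sigma^4)\Big].
\end{align*}
The coefficients of $\sigma^2$ differ by
$-\frac1{10}(\ddot g/g-2\dot g^2/g^2+g^6/8)=-\frac1{10}g^4J$, which proves the first formula.
Put $y_1=x_2-x_1$. Then \eqref{EL} gives first $y_1=y+O(y^4)$, and then
$3(y_1^2-y^2)=(\frac12-\frac1{10})J'y^5+O(y^6)$.
\end{proof}

\subsection{Conjugacies}
\subsubsection{Normalization}
A \textit{conjugacy} is a biholomorphic germ $\Phi$ between regular diagonal points with
$\Phi\circ T=\wt T\circ\Phi$. It preserves fixed points, and so induces a germ
$\phi\colon C\to\wt C$. Write
\[
\chi=\wt x\circ\Phi=\sum_{k\geq0}\chi_k(x)y^k,\qquad \Delta F=F\circ T-F .
\]
Then $\Phi=(\chi,\Delta\chi)$, and
\begin{equation}\label{Conj}
\Delta^2\chi=\wt N(\chi,\Delta\chi).
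\end{equation}
Since $\Delta^2(\chi_ky^k)=\chi_k''y^{k+2}+O(y^{k+3})$, the terms in $y^2$ show that
$\chi_0$ is affine. A homothety of ratio $c$ multiplies $\wt q$ by $c^2$.
After applying one to $\wt C$, we may therefore assume $\phi^*\wt q=q$ and choose $\wt x$
so that $\chi_0=x$. We then call $\Phi$ \textit{normalized}.
In this case the terms in $y^3$ and $y^4$ of \eqref{Conj} give
\begin{equation}\label{Chi}
\chi_1''=0,\qquad 15\,\chi_2''=\wt J'-J' .
\end{equation}
The one-form
\begin{equation}\label{Eta}
\eta=\chi_2\,dx
\end{equation}
does not depend on the choice of $x$.

\subsubsection{Analytic continuation}
\begin{lemma}\label{Cont}
A normalized conjugacy continues analytically along every path of regular points of $C$
along which $\phi$ continues with regular values.
\end{lemma}
\begin{proof}
Let $\Phi$ be defined at $(0,0)$, and let $N,\wt N$ be holomorphic near
$\{|x|\leq R\}\times\{0\}$. It suffices to extend $\chi$ to a neighborhood of
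$\{|x|<R/3\}\times\{0\}$.

Fix a large integer $n$. For $\vartheta\in[-2,2]$, let $k$ be an integer nearest to
$\vartheta n$. Let $|\xi|\leq R/3$. When $y=O(n^{-1})$, one step of $T^{\pm1}$ or
$\wt T^{\pm1}$ changes $y$ by $O(n^{-4})$. Hence $T^{-k}$ is defined at
$(\vartheta\xi,\xi/n)$ and sends it to a point $(O(n^{-1}),\xi/n+O(n^{-3}))$.
Since $\Phi=(x+O(y),y+O(y^2))$, the image of this point under $\Phi$ is
$(O(n^{-1}),\xi/n+O(n^{-2}))$. There $\wt T^k$ is defined, with first coordinate
$\vartheta\xi+O(n^{-1})$. These estimates are uniform in $\vartheta$ and $\xi$.
Near the origin $\Phi=\wt T^k\circ\Phi\circ T^{-k}$, so
$\xi\mapsto\chi(\vartheta\xi,\xi/n)$ extends holomorphically to $|\xi|\leq R/3$,
with modulus at most $R$.

Expand $\chi(x,\xi/n)=\sum_jp_j(x,\xi)$ into homogeneous polynomials.
By Cauchy's inequality, $|p_j(\vartheta,1)|\leq R(3/R)^j$ for $\vartheta\in[-2,2]$.
For $|\omega|=1$ we have $p_j(1+\omega^2,\omega)=\omega^jp_j(2\Re\omega,1)$.
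By the maximum principle, the same bound holds for $p_j(1+\omega^2,\omega)$ when
$|\omega|\leq1$; this is Bernstein's argument. Thus the series converges locally
uniformly on the image of
\[
(\xi,\omega)\longmapsto\xi\,(1+\omega^2,\omega),\qquad 0<|\xi|<R/3,\quad|\omega|<1 .
\]
This map is locally biholomorphic and fixes each point $(\xi,0)$, which proves the claim.
\end{proof}

\subsection{Special points of an ordinary curve}
Let $C$ be ordinary. Its special points are the points at infinity, the
\textit{isotropic points} (the zeros of $dz\,dw$), and the flexes.

\subsubsection{Local types}\label{Types}
Let $P\in C$. After a translation, and an exchange of $z$ and $w$ if necessary, we have one
of the following expansions in a coordinate $t$ centered at $P$, with $c,c'\neq0$.
\[
\begin{array}{l|c|c|c|c|c}
 &z&w&\operatorname{ord}_Pq&j&u_P(a)\\\hline
\text{regular}&t&ct+c't^2+\cdots&0&1&a-1\\
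\text{at infinity}&1/t&c/t+c't+\cdots&0&2&a-1\\
\text{isotropic}&t&ct^2+\cdots&-3&0&\log\frac{a+1}2\\
\text{flex}&t&ct+c't^3+\cdots&4&2&a^2+a-2
\end{array}
\]
The last two columns mean that
\begin{equation}\label{Slope}
\log\frac{m(t,at)}{m(t,t)}=\mathrm{const}\cdot t^jE(t,a),\qquad E(0,a)=u_P(a),
\end{equation}
where the constant is non-zero, $E$ is holomorphic near $(0,1)$, and $E(t,1)=0$.

\subsubsection{Blowing up}\label{Blow}
Take a multivalued Lazutkin coordinate $x$ tending to $0$ at $P$.
In the four cases, $x$, $x$, $x^2$ and $x^{3/5}$ respectively are holomorphic coordinates
at $P$. Put
\[
\zeta=x^{1/5},\qquad r=y/x,
\]
so that $t$ is a holomorphic function of $\zeta$ on a small disc $\D$.
The ratio $a=t_1/t_0$ is holomorphic in $(\zeta,r)$, and $(\zeta,a)$ is another coordinate
system at $(\zeta,r)=(0,0)$.

\begin{lemma}\label{Inner}
The map $T$ is holomorphic in $(\zeta,r)$ at $(0,0)$ and preserves $\{\zeta=0\}$.
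Its restriction $\tau_P\colon a\mapsto a'$ to this curve is given by
$u_P(1/a)+u_P(a')=0$. If $P$ is not a flex, $\tau_P$ is a parabolic M\"obius map.
\end{lemma}
\begin{proof}
By \eqref{Slope}, the law \eqref{Law} reads $E(t_1,1/a)+E(t_1,a')=0$, where $a'=t_2/t_1$.
Since $u_P'(1)\neq0$, the implicit function theorem applies. Moreover
$\zeta\circ T=\zeta(1+r)^{1/5}$. Away from the flexes, we get $a'=2-1/a$ or
$a'=(3a-1)/(a+1)$.
\end{proof}

Let $\cR=\mathcal O(\D)[[r]]$ and $\D^*=\D\setminus\{0\}$.
By Lemma \ref{Inner}, $N\in x\cR$, and $T^*$ is an automorphism of $\cR$ such that
$\Delta=T^*-1$ raises the order in $r$.

\begin{lemma}\label{Max}
An element of $\cR$ that converges near every point of $\D^*\times\{0\}$ converges near
$(0,0)$.
\end{lemma}
\begin{proof}
By compactness, the coefficient of $r^k$ is bounded by $K^{k+1}$ on a circle
$|\zeta|=\varepsilon$, for some $K$. The same bound holds inside the circle.
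\end{proof}

\section{Conjugacies near a flex}\label{SFlex}
In this section $C$ and $\wt C$ are ordinary, $P$ is a flex of $C$, and $\wt P$ is any point
of $\wt C$. We use the coordinates of \S\ref{Blow} at both points.
A \textit{conjugacy near} $(P,\wt P)$ is a conjugacy with $\chi_0=x$ defined at some point of
$\D^*\times\{0\}$. By Lemma \ref{Cont}, it continues along all paths in $\D^*$.
Our goal is the following.

\begin{proposition}\label{Match}
If there is a conjugacy near $(P,\wt P)$, then $\wt P$ is a flex, $\chi_1$ is a constant
integer, and $\chi_2=O(\zeta^4)$ as $\zeta\to0$.
\end{proposition}

\subsection{The cubic model}
\subsubsection{Adapted coordinates}
For functions $f,h$ of $t$, put
\[
Q(f,h)=\int_{t_0}^{t_1}\frac{df}{dt}\frac{dh}{dt}\,dt
-\frac{(f(t_1)-f(t_0))(h(t_1)-h(t_0))}{t_1-t_0}.
\]
We write $O_k$ for terms of degree at least $k$ in $(t_0,t_1)$.

\begin{lemma}\label{Adapt}
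There are a coordinate $t$ centered at $P$ and a number $\beta$ such that
\[
S=Q(t^3,t^3)+2\beta\,Q(t^3,t^5)+O_8,\qquad
x^3=c_0t^5\big(1+c_1\beta t^2+O(t^3)\big),
\]
where $c_0\neq0$ and $c_1$ are absolute constants. Multiplying $t$ by a fifth root of unity
gives another such coordinate.
\end{lemma}
\begin{proof}
In complex orthonormal coordinates, $C$ is the graph of a function $f=ct^3+\cdots$ with
$c\neq0$, and $ds=\sqrt{1+(df/dt)^2}\,dt$. Expanding the square roots in $\sigma$ and $L$
gives $S=12\,Q(f,f)+O_9$.

Let $\varphi$ be $f$ minus its affine interpolant at $t_0,t_1$. Then
$Q(f,f)=-\int\varphi\,(d^2\varphi/dt^2)\,dt$. This integral is unchanged by the substitution
$t=\hat t/(1+\mu\hat t)$, $\hat f=(1+\mu\hat t)f$, which preserves affine functions.
A suitable $\mu$ removes the quartic term of $f$. A rescaling of $t$ then gives the first
formula. Letting $t_1\to t_0$ in it yields
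$(dx/dt)^3=3t^2(1+\frac{20}3\beta t^2+O(t^3))$, and the second formula follows.
\end{proof}

\subsubsection{Two divergence statements}
The lowest term of an expansion in powers of $\zeta$, at fixed $r$, is called its
\textit{leading part}. It is homogeneous in $(t_0,t_1)$.
Let $S_0=Q(t^3,t^3)$, $\alpha_0$, $\Omega_0$ and $T_0$ be the leading parts of $S$, $\alpha$,
$\Omega$ and $T$. By Lemma \ref{Inner}, $T_0(t_0,t_1)=(t_1,t_2)$ is defined by
\begin{equation}\label{Cubic}
v(t_0,t_1)+v(t_1,t_2)=6t_1^2,\qquad v(t_0,t_1)=t_0^2+t_0t_1+t_1^2 .
\end{equation}
It acts on $a=t_1/t_0$ by the parabolic germ $\tau=\tau_P$.

\begin{theorem}\label{Model}
\begin{enumerate}
\item Every holomorphic germ tangent to the identity and commuting with $\tau$ is an integer
iterate of $\tau$. In particular, $\tau$ is not the time-one map of a holomorphic vector
field with a multiple zero.
\item There is no holomorphic germ $U(t_0,t_1)$ at $(1,1)$, homogeneous of degree $7$,
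with $U\circ T_0-U=Q(t^3,t^5)$.
\end{enumerate}
\end{theorem}

The proof is postponed to \S\ref{SModel}.

\subsection{First integrals and symmetries}
\subsubsection{The formal Hamiltonian}
We recall the interpolating Hamiltonian of Marvizi and Melrose \cite{MM}, keeping track of
its behavior at $P$. The series $X=\log T^*=\sum_{k\geq1}(-1)^{k-1}\Delta^k/k$ is a
derivation of $\cR$. It preserves $\Omega$, and $X(x)\in y(1+r\cR)$.
By Lemmas \ref{Exp} and \ref{Adapt}, $S\in y^3(1+r\cR)$, and so
$\Omega\in6y(1+r\cR)\,dy\wedge dx$. Integration in $y$ gives
\[
i_X\Omega=-d(2Y^3),\qquad Y\in y(1+r\cR),\qquad Y\circ T=Y .
\]
Let $X_0$ and $Y_0$ be the leading parts of $X$ and $Y$.

If $F=F_k(x)y^k+\cdots$ is a $T$-invariant formal series over a small disc in $\D^*$,
then $F_k'=0$. Subtracting $F_kY^k$ and repeating, we see that $F\in\C[[Y]]$.
In the same way, $T_0$-invariant series belong to $\C[[Y_0]]$.

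\begin{lemma}\label{Div}
For each $k\geq1$, the series $Y_0^k$ and the vector field $Y_0^kX_0$ diverge.
\end{lemma}
\begin{proof}
The Hamiltonian of $Y_0^kX_0$ is a non-zero multiple of $Y_0^{k+3}$. Hence convergence of
either would imply that of $Y_0$, and then that of $X_0$. The action of $X_0$ on functions of
$r$ would be a holomorphic vector field with a double zero and time-one map $\tau$.
This contradicts Theorem \ref{Model} (1).
\end{proof}

\subsubsection{Uniqueness}
\begin{lemma}\label{Uniq}
Every conjugacy $\Phi$ near $(P,\wt P)$ satisfies $\Phi^*\wt\Omega=\Omega$.
A conjugacy $\Theta$ of $T$ with itself near $(P,P)$ such that $x\circ\Theta=x+O(y^2)$ is
the identity.
\end{lemma}
\begin{proof}
Write $\Phi^*\wt\Omega=F\Omega$. Then $F=1+O(y)$ is holomorphic and $T$-invariant, so
$F\in\C[[Y]]\subset\cR$. By Lemmas \ref{Cont} and \ref{Max}, $F$ converges at $(0,0)$.
If $F\neq1$, the leading part of $F-1$ is a convergent non-zero multiple of some $Y_0^k$,
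contrary to Lemma \ref{Div}.

In particular, $\Theta$ preserves $\Omega$. The formal vector field $\log\Theta^*$ is therefore
Hamiltonian, with a $T$-invariant Hamiltonian that is $O(y^4)$.
Thus $\log\Theta^*=h(Y)X$ for some $h\in Y\C[[Y]]$.
It follows that $x\circ\Theta$ and $y\circ\Theta$ belong to $\cR$, and they converge at $(0,0)$
as before. If $h\neq0$, the leading part of $\Theta-\mathrm{id}$ is a convergent non-zero
multiple of some $Y_0^kX_0$ with $k\geq 1$. This again contradicts Lemma \ref{Div}.
\end{proof}

\subsection{A proof of Proposition \ref{Match}}
\subsubsection{Extension to $\zeta=0$}
By \eqref{Chi}, $\chi_0$ and $\chi_1$ are polynomials in $\zeta$.
Let $\Phi^\sharp$ be the continuation of $\Phi$ once around $\zeta=0$.
Lemma \ref{Uniq} applies to $\Phi^{-1}\circ\Phi^\sharp$ and shows that $\Phi^\sharp=\Phi$.
Hence all $\chi_k$ are single-valued on $\D^*$.

We claim that $x^{k-1}\chi_k$ is holomorphic on $\D$. This is clear for $k\leq1$.
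For $k\geq2$, the induction hypothesis says that $\sum_{j<k}\chi_jy^j\in x(1+r\cR)$.
This truncation solves \eqref{Conj} up to an error in $x\cR$, and the coefficient of $y^{k+2}$
in the error is $\pm\chi_k''$. Thus $\chi_k''=O(x^{-k-1})$ and $\chi_k=O(x^{1-k})$, as claimed.

So $\chi/x\in1+r\cR$, and it converges at $(0,0)$ by Lemma \ref{Max}.
The function $\wt r\circ\Phi=\Delta\chi/\chi=r+O(r^2)$, restricted to $\zeta=0$, conjugates
$\tau$ to $\tau_{\wt P}$. A parabolic M\"obius map embeds in a flow.
By Lemma \ref{Inner} and Theorem \ref{Model} (1), $\wt P$ is therefore a flex, and the
restriction equals $\tau^n$ for some $n\in\Z$.

We replace $\Phi$ by $\Phi\circ T^{-n}$ until the end of the proof.
Then $\Delta\chi/\chi=r$ on $\zeta=0$. The restriction of $\chi/x$ to $\zeta=0$ is thus
$\tau$-invariant, and hence equal to the constant $1$.

\subsubsection{Comparison of the generating functions}
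Choose coordinates $t,\wt t$ as in Lemma \ref{Adapt}, with $\wt t/t\to1$ as $\zeta\to0$.
Use them to regard $T$, $\wt T$ and $\Phi$ as maps in the same variables $(t_0,t_1)$.
Functions holomorphic in $(t_0^{1/3},a)$ expand into convergent homogeneous terms with degrees
in $\frac13\Z$, and the leading part of $\Phi$ is the identity. We claim that
\begin{equation}\label{Close}
\wt\beta=\beta,\qquad t_0\circ\Phi=t_0+O(t_0^4).
\end{equation}

Suppose not. Then there is a least $\delta\in(0,3)$ such that the term $v_0$ of degree
$1+\delta$ in $t_0\circ\Phi-t_0$, or the term $S_*$ of degree $5+\delta$ in $\wt S-S$, is
non-zero. Since $t_1\circ\Phi-t_1=(t_0\circ\Phi-t_0)\circ T$, the term of degree $1+\delta$ in
$\Phi-\mathrm{id}$ is the vector field $V=v_0\del_0+(v_0\circ T_0)\del_1$.
By \eqref{EL} for $S_0$,
\begin{equation}\label{VS}
V(S_0)=\alpha_0(V)\circ T_0-\alpha_0(V).
\end{equation}

By Lemma \ref{Uniq}, $\Phi^*\wt\alpha-\alpha=d\Psi$, with $\Psi$ holomorphic in
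$(t_0^{1/3},a)$ and zero on $t_0=0$. The identity $T^*\alpha-\alpha=dS$ and its analog for
$\wt T$ give
\[
\Psi\circ T-\Psi=\wt S\circ\Phi-S .
\]
The function $\Psi$ has no terms of degree less than $5+\delta$. Its term $\Psi_*$ of that degree
satisfies
\[
d\Psi_*=\mathcal L_V\alpha_0-\del_0S_*\,dt_0,\qquad
\Psi_*\circ T_0-\Psi_*=S_*+V(S_0).
\]
Put $U=\Psi_*-\alpha_0(V)$. This function is convergent and homogeneous of degree $5+\delta$.
By \eqref{VS} and Cartan's formula,
\[
dU=i_V\Omega_0-\del_0S_*\,dt_0,\qquad U\circ T_0-U=S_* .
\]
If $S_*\neq0$, then $\delta=2$ and $S_*=2(\wt\beta-\beta)Q(t^3,t^5)$, contrary to
Theorem \ref{Model} (2). So $S_*=0$. Then $U$ is a homogeneous element of $\C[[Y_0]]$ of positive
degree, and $U=0$ by Lemma \ref{Div}. Hence $V=0$, which contradicts the choice of $\delta$.
This proves \eqref{Close}.

\subsubsection{End of the proof}
By \eqref{Close} and Lemma \ref{Adapt}, $\chi=x(1+O(\zeta^9))$.
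Hence $\chi_1=O(\zeta^9)$ and $\chi_2=O(\zeta^4)$. Being affine in $x=\zeta^5$, the function
$\chi_1$ vanishes. Composing with $T^n$ again changes $\chi_1$ to $n$ and leaves $\chi_2$
unchanged. \qed

\section{Rigidity of algebraic billiards}\label{SRig}
We now combine the information from all the flexes.

\subsection{Statement of the main theorem}
\begin{theorem}\label{Main}
Let $C$ and $\wt C$ be ordinary, and let $\Phi$ be a conjugacy.
Then $\Phi=(G\times G)\circ T^n$ for some $n\in\Z$ and some similarity $G$ with $G(C)=\wt C$.
\end{theorem}

If $\Phi$ is the complexification of a real conjugacy, the affine map $G$ sends a curved real arc
into the real plane, and so $G$ is real. Thus Theorem \ref{Main} implies Theorem \ref{IA}.
For the proof, we may assume that $\Phi$ is normalized.

\subsection{A common covering}
\subsubsection{Double coverings}
Let $\widehat C\to C$ be the double covering on which $\sqrt{dz\,dw}$ is single-valued.
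It is branched exactly at the isotropic points. We name the points of a covering of $C$ after
their images. By \S\ref{Types}, the pull back of $q$ to $\widehat C$ is holomorphic, has zeros
of order four at the flexes, and has no other zeros.

Let $n_{\rm fl}$ and $n_{\rm iso}$ be the numbers of flexes and of isotropic points on
$\widehat C$. Computing the degree of $q$ on $C$, we get
\begin{equation}\label{Count}
2n_{\rm fl}-3n_{\rm iso}=12\,(\operatorname{genus}(C)-1)>0 .
\end{equation}
The inequality $n_{\rm iso}<\frac23n_{\rm fl}$ persists on finite unramified coverings of
$\widehat C$.

\subsubsection{Continuation of $\phi$}
\begin{lemma}\label{Cover}
There is a compact connected Riemann surface $\Sigma$, unramified over the double coverings of both
$C$ and $\wt C$, on which $q=\wt q$ and whose two projections are locally related by $\phi$.
\end{lemma}
\begin{proof}
Let $\cX$ and $\wt\cX$ be the universal coverings of the two double coverings.
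They are complete for the flat metrics $|q|^{1/6}$ and $|\wt q|^{1/6}$, whose cone points are the
flexes. We show that $\phi$ continues as a local biholomorphism along every piecewise straight
path $c\colon[0,1]\to\cX$ starting at its base point.

Suppose that it continues along $c|_{[0,1)}$. The image path has finite length, so it tends to a
point $\wt P$. Put $P=c(1)$. Near the end of the path, $\phi$ is given by $\wt x=x$ in Lazutkin
coordinates vanishing at $P$ and $\wt P$. Make small detours around the finitely many earlier points
where $c$ or $\phi\circ c$ is special. Then Lemma \ref{Cont} continues $\Phi$ to the last part of the
path. By Proposition \ref{Match}, applied to $\Phi$ or to $\Phi^{-1}$, the point $P$ is a flex if and
only if $\wt P$ is. Hence $x^{3/5}$ or $x$ is a local coordinate at both points, and $\phi$ continues
to $P$.

By the monodromy theorem, applied to $\phi$ and to $\phi^{-1}$, we obtain an isomorphism
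$(\cX,q)\simeq(\wt\cX,\wt q)$. The group $\operatorname{Aut}(\cX,q)$ permutes the flexes with finite
stabilizers. Each of the two deck groups has finitely many orbits on the non-empty set of flexes, and so
has finite index in $\operatorname{Aut}(\cX,q)$. We take for $\Sigma$ the quotient of $\cX$ by their
intersection.
\end{proof}

On $\Sigma$, the flexes of the two curves coincide. At this stage we do not know that their isotropic
points do.

\subsection{Vanishing of the one-form}
By Lemma \ref{Cont}, $\Phi$ and the form $\eta$ in \eqref{Eta} continue along every path in $\Sigma$ that
avoids the special points of both curves.

\begin{lemma}\label{Van}
We have $\eta=0$ and $\wt J=J$.
\end{lemma}
\begin{proof}
We first show that $\eta$ is single-valued. By \eqref{Chi}, two determinations of $\chi_2$ at a point
differ by an affine function $\ell$ of $x$. By Proposition \ref{Match}, every continuation of $\ell$ tends
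to $0$ at every flex. A shortest path between two distinct flexes of $\cX$ contains a straight segment
which joins two flexes and has no flex in its interior. The continuation of $\ell$ along this segment
vanishes at two different values of $x$. Hence $\ell=0$.

At a flex, $t=\zeta^3$ is a coordinate, and $\eta=O(\zeta^4)\,d(\zeta^5)=O(t^2)\,dt$.
At any other point of $\Sigma$, we use $x$ as a coordinate centered there.
The function $g$ is a unit at regular points and has a simple zero at points at infinity, so $J$ has at most
a simple pole at these points. At an isotropic point, $dw/dz$ has order $\pm2$, and so
\begin{equation}\label{Pole}
g=\pm\frac ix+O(1),\qquad J=\frac{15}{8x^2}+O(x^{-1}).
\end{equation}
The same holds for $\wt C$. Since $\chi_2$ is single-valued and $15\chi_2'=\wt J-J+\mathrm{const}$, the form
$\eta$ has at most simple poles at the isotropic points of the two curves, and no other poles.

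We now count points on $\Sigma$. The divisor of $q$ shows that the canonical degree is
$\frac23n_{\rm fl}$. If $\eta\neq0$, then \eqref{Count} for both curves gives
\[
\tfrac23n_{\rm fl}=\deg\operatorname{div}\eta
\geq2n_{\rm fl}-n_{\rm iso}-\wt n_{\rm iso}>\tfrac23n_{\rm fl},
\]
which is absurd. So $\eta=0$, and $\wt J-J$ is constant by \eqref{Chi}.
The differential $(\wt J-J)\,dx^2$ is single-valued around a flex, whereas $dx^2$ is not.
Hence the constant is zero.
\end{proof}

\subsection{End of the proof of Theorem \ref{Main}}
Take a point of $\Sigma$ that is isotropic for $C$. By \eqref{Pole} and Lemma \ref{Van}, it is isotropic for
$\wt C$ as well. Choose the sign in $g_1=\pm\wt g$ so that $h=g-g_1$ is holomorphic there.
Both $g$ and $g_1$ solve $g''=Jg-g^3/8$. Hence
\[
h''=\Big(J-\frac{g^2+gg_1+g_1^2}8\Big)h=\Big(\frac9{4x^2}+O(x^{-1})\Big)h .
\]
If $h$ had finite order $k$ at $x=0$, we would have $k(k-1)=9/4$. So $h=0$.

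It follows that $d\wt\psi=\pm d\psi$ and, since $q=\wt q$, that $d\wt z\,d\wt w=dz\,dw$.
After exchanging $\wt z$ and $\wt w$ if necessary, we get $d\wt z=c\,dz$ and $d\wt w=c^{-1}dw$ for a
constant $c$. Thus $\phi$ is the restriction of a similarity $G$.

Finally, $(G\times G)^{-1}\circ\Phi$ is a conjugacy of $T$ with itself that induces the identity on $C$.
Continue it to the vicinity of a flex. By Proposition \ref{Match}, its coefficient $\chi_1$ is an integer $n$.
By Lemma \ref{Uniq}, it equals $T^n$. \qed

\subsection{A second curve with arbitrary singularities}
Let $d\geq4$. A general curve of degree $d$ is nonsingular, ordinary, and has no non-trivial automorphism.
Hence the following implies Theorem \ref{IB}.

\begin{theorem}\label{Deg}
Let $C$ be a nonsingular ordinary curve of degree $d$ preserved by no similarity other than the identity.
Then the conclusion of Theorem \ref{Main} holds for every irreducible curve $\wt C$ with
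$2\leq\deg\wt C\leq d$.
\end{theorem}
\begin{proof}
Normalize $\Phi$. Let $W$ be the open set of regular points of $\wt C$ at which $\wt T$ is conjugate to a germ
of $T$. By Theorem \ref{Main} for the pair $(C,C)$, any two such conjugacies at a point induce the same germ
$\wt C\to C$. So $\phi^{-1}$ extends to a holomorphic map $p\colon W_0\to C$ on a component $W_0$ of $W$, with
$p^*q=\wt q$.

Let $\wt P$ be a regular point in the closure of $W_0$. Take a small disc $B$ about $\wt P$ and a point of
$B\cap W_0$. Since $C$ is compact, the image of this point lies in one of finitely many coordinate discs as in
\S\ref{Blow}, at a distance from its boundary greater than the diameter of $B$. There $p$ is given by
$x=\wt x+c$. It therefore continues with regular values along all paths in $B\setminus\{\wt x=-c\}$.
By Lemma \ref{Cont}, this set lies in $W_0$, and $p$ extends over $B$ by boundedness.
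Hence $p$ extends to all regular points of $\wt C$. As $C$ has genus at least two, $p$ extends to $\wt C$ by the
big Picard theorem.

The genus of $\wt C$ is thus at least $(d-1)(d-2)/2$. So $\wt C$ is nonsingular of degree $d$, and $p$ is an
isomorphism by the Riemann--Hurwitz formula. Every isomorphism between nonsingular plane curves of degree at least
four is projective \cite[Appendix A]{ACGH}. Hence $\phi$ is the restriction of a projective map $G$.

For a homogeneous parametrization $\Gamma(t)$ of $C$ and the circular points $I_\pm$, we have
\[
q=\mathrm{const}\cdot
\frac{\det(\Gamma,\Gamma_t,\Gamma_{tt})^4}{\det(\Gamma,\Gamma_t,I_+)^3\det(\Gamma,\Gamma_t,I_-)^3}\,dt^6 .
\]
The differential $G^*\wt q=q$ is given by the same formula with $G^{-1}I_\pm$ in place of $I_\pm$.
Regard points as linear forms on the dual plane. Then the quadratic forms $I_+I_-$ and
$(G^{-1}I_+)(G^{-1}I_-)$ are proportional on the dual curve of $C$. That curve is irreducible of degree
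$d(d-1)>2$, so the two forms are proportional. Thus $G$ is a similarity, $\wt C$ is ordinary, and
Theorem \ref{Main} applies.
\end{proof}

\section{Proof of Theorem \ref{Model}}\label{SModel}
Both parts are proved in the same way. A convergent solution extends to a half-plane by iteration, and to the
opposite half-plane by time reversal. Its behavior at infinity then gives a contradiction.

\subsection{Preliminary}
\subsubsection{An invariant half-plane}
Use the coordinate $u=u(a)=a^2+a-2$. Its inverse $a=-\frac12+\sqrt{u+9/4}$ is holomorphic off $(-\infty,-9/4]$.
By Lemma \ref{Inner},
\begin{equation}\label{Tau}
\tau(u)=-u(1/a)=2-a^{-1}-a^{-2},\qquad\tau^{-1}(u)=-\tau(-u),
\end{equation}
where the second identity holds because the germ $-\tau$ is an involution.

Let $\HH=\{\Re u\geq0\}$. On $\HH$ we have $\Re a\geq1$. Put $Z=1/u$ and $f(Z)=1/\tau(u)$.
From $u=(a-1)(a+2)$ and $\tau(u)=(a-1)(2a+1)/a^2$, we get
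\[
f(Z)=Z+\frac12+\frac1{4(a+a^{-1})+10}=Z+\frac59+e(Z),\qquad
e(Z)=-\frac{u^2}{9(2a+1)(a+2)^3}.
\]
Hence, for $\Re Z\geq0$ and $Z\neq0$,
\begin{equation}\label{Est}
\Re f(Z)\geq\Re Z+\tfrac12,\qquad|e(Z)|\leq\frac1{729|Z|^2}.
\end{equation}
In particular, $\tau(\HH)\subset\HH$, and $|\tau^n|\leq2/n$ on $\HH$ for $n\geq1$.

\subsubsection{The Fatou coordinate}\label{Fatou}
On $\Pi=\{\Re Z>4/9\}$, put $A(Z)=Z+\sum_{n\geq0}e(f^n(Z))$.
Then $A\circ f=A+\frac59$, and $A(Z)-Z\to0$ as $\Re Z\to\infty$.
Since $\Re f^n(Z)\geq\frac49(n+1)$, \eqref{Est} gives
\[
|A(Z)-Z|\leq\frac1{144}\sum_{n\geq1}\frac1{n^2}<\frac1{80}.
\]
By Rouch\'e's theorem, every point with real part greater than $\frac49+\frac1{80}$ has exactly one preimage in $\Pi$,
and this preimage is simple. Note that $\frac12-\frac1{80}>\frac49+\frac1{80}$. So, for $\lambda\geq0$, the map
\[
f_\lambda=A^{-1}\circ\big(A+\tfrac59\lambda\big)
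\]
is holomorphic and injective near $\{\Re Z\geq\frac12\}$, with values in $\Pi$.
For real $Z$, the value $f_\lambda(Z)$ is real and strictly increasing in $\lambda$.

\subsection{Fractional iterates}
We prove part (1). The formal germs tangent to the identity and commuting with $\tau$ are its formal iterates
$\tau^\lambda$, $\lambda\in\C$. By the theorem of \'Ecalle \cite{Ec} and Liverpool \cite{Li}, those $\lambda$ for which
$\tau^\lambda$ converges form either $\C$ or a group $\frac1n\Z$. It thus suffices to exclude the convergence of
$\rho=\tau^\lambda$ for $0<\lambda<1$.

Suppose that $\rho$ converges. In the coordinate $Z$, the function $A\circ\rho-A$ is $f$-invariant for large $\Re Z$ and
tends to $\frac59\lambda$. So $\rho$ agrees with $f_\lambda$. By \eqref{Est} and \S\ref{Fatou}, $\rho\circ\tau$ extends
holomorphically to a neighborhood of $\HH$, and it maps $\HH\setminus\{0\}$ into the disc $\{|u-\frac98|<\frac98\}$.
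By \eqref{Tau}, $\tau^{-1}$ is meromorphic off $[\frac94,\infty)$. Hence $\rho=\tau^{-1}\circ\rho\circ\tau$ is meromorphic
near $\HH$.

As $u\to\infty$ in $\HH$, we have $\tau(u)=2-u^{-1/2}+O(u^{-1})$.
By \S\ref{Fatou}, $\rho'(2)\neq0$ and $\tau(2)<\rho(2)<2$.
Moreover, $\tau$ is an increasing diffeomorphism from $(0,\infty)$ onto $(0,2)$. Therefore
\begin{equation}\label{Inf}
\rho(u)=c+c'u^{-1/2}+O(u^{-1}),\qquad2<c<\infty,\quad c'\neq0 .
\end{equation}
The same conclusions hold for $\hat\rho=\tau^{1-\lambda}$, which converges as well.

Now consider
\[
\pi(u)=\frac{(u+3)^3}{(u+2)^2}=\frac{(a^2+a+1)^3}{a^2(a+1)^2},\qquad
\pi'(u)=\frac{u(u+3)^2}{(u+2)^3}.
\]
This function is invariant under $a\mapsto1/a$, that is, $\pi(-\tau(u))=\pi(u)$.
By \eqref{Tau}, $\tau^{\lambda-1}(u)=-\hat\rho(-u)$. So near $u=0$,
\[
\pi(-\rho(u))=\pi(\tau^{\lambda-1}(u))=\pi(-\hat\rho(-u)).
\]
The left side is meromorphic near $\HH$, and the right side near $-\HH$. By the identity theorem along the imaginary axis,
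they define a meromorphic function $M$ on $\C$. It is bounded near infinity by \eqref{Inf}, and hence rational.
On the other hand, the local degree $k$ of $\pi$ at $-c$ is $1$ or $3$. So $M(u)-\pi(-c)$ is asymptotic to a non-zero multiple
of $u^{-k/2}$ as $u\to+\infty$. No rational function behaves in this way. This proves (1).

\subsection{The difference equation}
We prove part (2). Suppose that $U$ is a solution. We have
\[
Q(t^3,t^5)=\tfrac{15}7(t_1^7-t_0^7)-v(t_0,t_1)(t_1^5-t_0^5).
\]
Hence $U_1=U-\frac{15}7t_0^7+v(t_0,t_1)\,t_0^5$ satisfies
\[
U_1(t_1,t_2)-U_1(t_0,t_1)=t_1^5\big(v(t_1,t_2)-v(t_0,t_1)\big)
\]
whenever \eqref{Cubic} holds. Exchanging $t_0$ and $t_2$, we see that $U_1(t_1,t_0)$ solves the same equation.
By averaging, we may assume that $U_1$ is symmetric.

Define a germ $F$ at $0$ by $F(u(a))=U_1(a,1)$. The equation at $t_1=1$, and the homogeneity and symmetry of $U_1$, give
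respectively
\begin{equation}\label{Two}
F(-u)=F(u)-2u,\qquad F(u(a))=a^7F(u(1/a)).
\end{equation}
Combining them, we obtain
\[
F(u)=a^7\big(F(\tau(u))-2\tau(u)\big).
\]
Iterate this identity $n$ times, where $2/n$ is less than the radius of convergence of $F$.
By \eqref{Est}, this extends $F$ holomorphically to a neighborhood of $\HH$.
The factor in parentheses is bounded on $\HH$, so $F(u)=O(|u|^{7/2})$ as $u\to\infty$ there.
The first identity in \eqref{Two} then extends $F$ to an entire function with the same growth.

Thus $F$ is a polynomial of degree at most three, and $F(u)-u$ is even.
So $p(a)=F(u(a))$ is a non-zero polynomial of degree at most four.
The second identity in \eqref{Two} reads $p(a)=a^7p(1/a)$, and forces $p=c\,a^3(a+1)$.
But $p(a)=p(-1-a)$, because $u(a)=u(-1-a)$. Hence $p$ has the same order at $0$ and at $-1$.
This contradiction proves (2). \qed

\end{document}
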